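\documentclass[10pt]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{observation}[proposition]{Observation}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\theoremstyle{plain}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\ct}{ct}
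\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\CH}{\mathbb{CH}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[1]{\left\langle #1\right\rangle}
\newcommand{\wt}[1]{\widetilde{#1}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{Volume comparison and entropy rigidity of K\"ahler metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a lower bound on the holomorphic sectional curvature alone controls volumes in a complete K\"ahler manifold. Every ball has at most the volume of the corresponding ball in the complex space form, with equality only if the two are isometric. The Bishop--Gromov inequality holds up to a dimensional constant, so these manifolds form a Gromov--Hausdorff precompact class. We then characterize complex hyperbolic space by its volume growth entropy. This generalizes a theorem of Ledrappier and Wang, who assumed a bound on all bisectional curvatures.
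\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complete Riemannian manifold, let $p \in X$, and write $B_R(p)$ for the open ball of radius $R$ about $p$. The \emph{volume growth entropy} of $X$ is
\[
h_{vol}(X) := \limsup_{R \to \infty} \frac{1}{R} \log \Vol B_R(p).
\]
It dominates the Poincar\'e exponent of every discrete group of isometries of $X$, and equals it when the group is cocompact.

The usual source of upper bounds for $h_{vol}$ is the Bishop--Gromov theorem, which requires a lower bound on the Ricci curvature. Ledrappier and Wang~\cite{LW2010} proved that, among universal covers of closed manifolds, only real hyperbolic space attains the resulting bound. Barthelm\'e, Marquis and Zimmer~\cite{BMZ2017} studied the same question for quotients of finite volume and for Hilbert metrics. The first of these papers also treats K\"ahler metrics, under a bound on the bisectional curvature, and the second remarks on such a version.

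We prove here that for K\"ahler metrics it is enough to bound the curvature of the complex lines. This hypothesis gives no lower bound on the Ricci curvature, so even the volume comparison theorems (Theorems~\ref{thm:absolute} and~\ref{thm:relative}) need a new proof. The characterization of complex hyperbolic space (Theorem~\ref{thm:entropy}) will follow from a perturbed form of Theorem~\ref{thm:absolute} and smooth ergodic theory.

\subsection{Volume comparison}\

Throughout, $(X,\omega)$ is a connected K\"ahler manifold of complex dimension $n \geq 2$, with complex structure $J$. The \emph{holomorphic sectional curvature} $H(v)$ of a unit vector $v$ is the sectional curvature of the plane spanned by $v$ and $Jv$. Given $\kappa \in \Rb$, let $\sn$ be the solution of $y''+\kappa y=0$ with $y(0)=0$ and $y'(0)=1$. Let $X_\kappa$ be the simply connected complex space form with $H \equiv 4\kappa$. Thus $X_0=\Cb^n$, and $X_{-1}$ is complex hyperbolic space $\CH^n$. The diameter of $X_\kappa$ is $D_\kappa=\pi/(2\sqrt{\kappa})$ if $\kappa>0$, and $D_\kappa=\infty$ otherwise. Its balls of radius $R<D_\kappa$ have volume
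\[
V_\kappa(R) = \frac{\pi^n}{n!}\sn(R)^{2n}.
\]

The K\"ahler form of the Bishop--Gromov theorem is due to Li and Wang.

\begin{theorem}\cite{LiW2005}
Suppose $X$ is complete and its bisectional curvature tensor is bounded below by that of $X_\kappa$. Then $\Vol B_R(p)/V_\kappa(R)$ is non-increasing in $R$ and at most $1$.
\end{theorem}

The condition $H \geq 4\kappa$ is far weaker. For example, the K\"ahler curvature tensor on $\Cb^2$ with $H(v)=t(|v_1|^2-3|v_2|^2)^2$ has $H \geq 0$ for every $t>0$, while one of its Ricci eigenvalues tends to $-\infty$ with $t$. Hitchin~\cite{Hit1975} found metrics with $H>0$ on all Hirzebruch surfaces, although only two of these surfaces carry a K\"ahler metric of positive Ricci curvature.

Some comparison theorems do survive. Tsukamoto~\cite{Tsu1957} bounded the diameter by $D_\kappa$, one eigenvalue of the complex Hessian of the distance function can be estimated (see~\cite{TY2012,Liu2016}), and Liu~\cite{Liu2016} proved a three-circle theorem for holomorphic functions. Recently Datar and Seshadri~\cite{DS2026} obtained the sharp bound on the total volume of a compact K\"ahler manifold with positive holomorphic sectional curvature, together with its equality case. We know of no earlier bound, sharp or not, for the volume of balls when $\kappa \leq 0$.

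Our first result is the sharp bound for every radius and every sign of $\kappa$.

\begin{thmintro}\label{thm:absolute}
Suppose $(X,\omega)$ is a complete K\"ahler manifold with $H \geq 4\kappa$. Then
\[
\Vol B_R(p) \leq V_\kappa(R)
\]
for all $p \in X$ and $0<R<D_\kappa$. Equality holds if and only if $B_R(p)$ is holomorphically isometric to a ball of radius $R$ in $X_\kappa$.
\end{thmintro}

When $\kappa>0$, letting $R \to D_\kappa$ gives back the bound on the total volume. There is also a relative version, which needs no assumption of non-collapsing.

\begin{thmintro}\label{thm:relative}
There is a constant $C_n$, depending only on $n$, with the following property. If $(X,\omega)$ is a complete K\"ahler manifold with $H \geq 4\kappa$ for some $\kappa \leq 0$, then
\[
\frac{\Vol B_R(p)}{V_\kappa(R)} \leq C_n \frac{\Vol B_r(p)}{V_\kappa(r)}
\]
for all $p \in X$ and $0<r\leq R$.
\end{thmintro}

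Several basic facts about Ricci curvature therefore hold for holomorphic sectional curvature as well.

\begin{corintro}\label{cor:compactness}\
\begin{enumerate}
\item For fixed $n$ and $\kappa$, the pointed complete K\"ahler $n$-manifolds with $H \geq 4\kappa$ form a precompact class in the pointed Gromov--Hausdorff topology.
\item There is $\epsilon_n>0$ such that, if $X$ is complete with $H \geq -4$ and $\Gamma$ is a discrete group of isometries, then the elements of $\Gamma$ moving a given point by less than $\epsilon_n$ generate a virtually nilpotent group.
\item If $X$ is complete with $H \geq 0$, then every finitely generated subgroup of $\pi_1(X)$ has polynomial growth of degree at most $2n$, and hence is virtually nilpotent.
\end{enumerate}
\end{corintro}

\begin{remark}
The proofs replace the Laplacian comparison theorem by a complex Monge--Amp\`ere equation. One non-positive eigenvalue says nothing about a trace, but it is enough to keep Monge--Amp\`ere mass out of a region. Our mass inequality (Proposition~\ref{prop:mass}) is a version, for complete manifolds, of the holomorphic Morse inequality of Demailly~\cite{Dem1985}, and we prove it with the penalized equation of Berman~\cite{Ber2019}. The maximum principle along complex radial directions is the one in Liu's three-circle theorem. Envelopes with a prescribed pole were studied by Ross and Witt Nystr\"om~\cite{RW2017}. The idea of bounding a volume through orders of vanishing at a point appears, in algebraic form, in~\cite{Zha2022} and~\cite{DS2026}.
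\end{remark}

\subsection{Entropy rigidity}\

By Theorem~\ref{thm:absolute}, every complete K\"ahler manifold with $H \geq -4$ satisfies
\[
h_{vol}(X) \leq 2n = h_{vol}(\CH^n).
\]
Under the hypothesis of Li and Wang, the equality case is known when $X$ covers a closed manifold.

\begin{theorem}\cite{LW2010}
Let $X$ be the universal cover of a closed K\"ahler manifold whose bisectional curvature tensor is bounded below by that of $\CH^n$. If $h_{vol}(X)=2n$, then $X$ is isometric to $\CH^n$.
\end{theorem}

We obtain the same conclusion from holomorphic sectional curvature.

\begin{thmintro}\label{thm:entropy}
Let $(X,\omega)$ be a complete, simply connected K\"ahler manifold of complex dimension $n$, and let $\Gamma$ be a discrete group of holomorphic isometries of $X$. Assume that
\begin{enumerate}
\item $H \geq -4$;
\item $\Gamma$ acts freely and $\Gamma \backslash X$ is compact;
\item $h_{vol}(X)=2n$.
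\end{enumerate}
Then $X$ is holomorphically isometric to $\CH^n$.
\end{thmintro}

Let $\lambda_0(X)$ be the bottom of the spectrum of the Laplacian. The estimate $\lambda_0(X) \leq n^2$ was proved by Li and Wang~\cite{LiW2005} under a bisectional curvature bound, and by Munteanu~\cite{Mun2009} under a Ricci curvature bound. Since $\lambda_0 \leq h_{vol}^2/4$ by~\cite{Bro1981}, Theorems~\ref{thm:absolute} and~\ref{thm:entropy} give:

\begin{corintro}
If $X$ is a complete K\"ahler manifold with $H \geq -4$, then $\lambda_0(X) \leq n^2$. If $X$ is the universal cover of a closed K\"ahler manifold, then equality holds only for $\CH^n$.
\end{corintro}

\begin{remark}
We leave two questions open. We do not know whether $C_n=1$ is admissible in Theorem~\ref{thm:relative}. Nor do we know whether compactness in Theorem~\ref{thm:entropy} can be weakened to finite volume, as in~\cite{BMZ2017}.
\end{remark}

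\section{Volume comparison for K\"ahler metrics}

In this section we prove Theorems~\ref{thm:absolute} and~\ref{thm:relative} and Corollary~\ref{cor:compactness}. We fix a complete K\"ahler manifold $(X,\omega)$ and a point $p$, and we write $d_p=d(p,\cdot)$.

\subsection{A mass inequality}

We normalize $d^c=\frac{i}{4}(\bar\partial-\partial)$, so that $dd^c|z|^2$ is the Euclidean K\"ahler form on $\Cb^n$. The Riemannian volume form is $\omega^n/n!$. For a real function $\psi$ and a tangent vector $T$,
\begin{equation}\label{eq:conventions}
d\psi \wedge d^c\psi \leq \tfrac14\abs{\nabla \psi}^2 \omega, \qquad
4\,dd^c\psi(T,JT)=\nabla^2\psi(T,T)+\nabla^2\psi(JT,JT).
\end{equation}
We abbreviate $\omega_\psi=\omega+dd^c\psi$.

\begin{definition}
A function $u$ is a \emph{supersolution at $x$} if there is no smooth function $\psi$, defined near $x$, such that $\psi \leq u$, $\psi(x)=u(x)$, and $\omega_\psi>0$ at $x$.
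\end{definition}

\begin{observation}\label{obs:min}
If $u$ is a supersolution at $x$, and $u' \leq u$ near $x$ with equality at $x$, then $u'$ is a supersolution at $x$.
\end{observation}

The following proposition involves no curvature assumption. It says that the volume of the set where a supersolution is negative is paid for by Monge--Amp\`ere mass on the set where the supersolution property fails. The proof is in Appendix~\ref{sec:mass}.

\begin{proposition}\label{prop:mass}
Let $u \leq 0$ be a continuous function on $X$ with compact support. Let $W$ be a relatively compact open set and $K \subset W$ a compact set. Let $q \in C^\infty(W)$ satisfy $q \geq u$, and let $F \in C_c^\infty(W)$ be non-negative. Assume that
\begin{enumerate}
\item whenever $u(x)<0$, either $u$ is a supersolution at $x$, or $x \in K$ and $u(x)=q(x)$;
\item $\omega_q^n \leq F\omega^n$ at each point of $K$ where $\omega_q>0$.
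\end{enumerate}
Then for every $\tau \in (0,1)$ and every compact set $L \supset W$, there is a smooth function $\varphi$ on a neighborhood of $L$ such that $\omega_\varphi>0$, $\min u-\tau \leq \varphi \leq u$, and
\[
(1-\tau)\int_{\{u<-2\tau\}} \omega^n \leq \tau+(1+\tau)\int_W \min\{F\omega^n,\omega_\varphi^n\}.
\]
\end{proposition}

When the exceptional set is a single logarithmic pole, the mass can be computed exactly.

\begin{corollary}\label{cor:pole}
Let $u_0 \colon X \to [-\infty,0]$ be continuous, compactly supported, and finite away from $p$. Suppose that $u_0$ is a supersolution at each $x \neq p$ with $u_0(x)<0$, and that $u_0 \geq a\log d_p^2-C$ near $p$ for some $a,C>0$. Then
\[
\Vol\{u_0<0\} \leq \frac{\pi^na^n}{n!}.
\]
\end{corollary}

\begin{proof}
Fix $a'>a$. Choose a relatively compact coordinate ball $W=\{|z|<2\}$ centered at $p$, on which $\omega=dd^c\phi$ with $\phi$ bounded. For $\epsilon>0$ put
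\[
q=a'\log(|z|^2+\epsilon^2)-\phi+C',
\]
where $C'$ is independent of $\epsilon$ and so large that $q>0$ for $|z|\geq 1$. Since $a'>a$, we can choose $s \in (0,1)$ small, and then $\epsilon$ small, so that $q<u_0$ on $\{|z|=s\}$ and $q<0$ on $\{|z|\leq s\}$. Define
\[
u=q \ \text{ on } \{|z|\leq s\}, \qquad u=\min\{u_0,q\} \ \text{ on } \{s\leq |z|<2\}, \qquad u=u_0 \ \text{ elsewhere}.
\]
This function is continuous and finite, and $\{u_0<0\} \subset \{u<0\}$. By Observation~\ref{obs:min}, it satisfies hypothesis (1) of Proposition~\ref{prop:mass} with $K=\{|z|\leq 1\}$.

The form $\omega_q=a'dd^c\log(|z|^2+\epsilon^2)$ is a multiple of a Fubini--Study form, and the integral of its $n$-th power over $\Cb^n$ is $(\pi a')^n$. Let $F$ be $\omega_q^n/\omega^n$ multiplied by a cutoff function equal to $1$ on $K$. Then $\int F\omega^n \leq (\pi a')^n$. Apply Proposition~\ref{prop:mass}, let $\tau \to 0$, and then let $a' \to a$.
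\end{proof}

\subsection{Perturbed distance functions}\label{sec:perturbed}

From now on $H \geq 4\kappa$. We put $\cs=\sn'$ and $\ct=\cs/\sn$, and we define a function on the unit tangent bundle by
\[
b:=H-4\kappa \geq 0.
\]
The inequalities in Theorems~\ref{thm:absolute} and~\ref{thm:relative} use only the distance function $d_p$. For the equality cases we need to know that the metric can be shrunk slightly wherever $b>0$ without losing the comparison, so we treat both situations together.

Let $\zeta \colon X \to [0,1]$ be a smooth function that vanishes on $B_\eta(p)$ for some $\eta>0$. Assume that $\zeta$ and the curvature tensor are bounded on $\supp \zeta$, together with their first two covariant derivatives. The choice $\zeta=0$ is allowed. For a unit vector $v \in T_xX$ put $\hat b(v)=\zeta(x)b(v)$, and for any $v \neq 0$ put
\[
\norm{v}_\epsilon=\left(1-\epsilon\, \hat b(v/|v|)^3\right)|v|.
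\]
For small $\epsilon \geq 0$ this is a smooth, strongly convex Finsler metric with $|v|/\sqrt2 \leq \norm{v}_\epsilon \leq |v|$. In particular it is complete. Let $\rho$ be the distance from $p$ for this metric, so that $d_p/\sqrt2 \leq \rho \leq d_p$.

\begin{lemma}\label{lem:barrier}
Let $R_0=\infty$ if $\kappa \leq 0$, and fix $R_0<D_\kappa$ if $\kappa>0$. There are $c,C,\epsilon_0>0$ such that the following holds for $\epsilon \leq \epsilon_0$. If $0<\ell:=\rho(x)<R_0$, then there are a vector $T \in T_xX$ and a smooth function $\wt\rho$ near $0 \in \Cb$ with
\[
\rho(\exp_x(zT)) \leq \wt\rho(z), \qquad \wt\rho(0)=\ell,
\]
and such that, writing $\beta=\hat b(T/|T|)$,
\[
|T|^2 \leq 1+C\epsilon\beta^2, \qquad 1 \leq \abs{\nabla\wt\rho(0)}^2 \leq 1+C\epsilon\beta^2, \qquad \Delta\wt\rho(0) \leq 2\ct(2\ell)-c\beta^2.
\]
Moreover $|T|^2 \leq 2$.
\end{lemma}

\begin{proof}
Let $\gamma \colon [0,\ell] \to X$ be a minimizing geodesic of $\norm{\cdot}_\epsilon$ from $p$ to $x$, with $\norm{\dot\gamma}_\epsilon=1$. Write $T(t)=\dot\gamma(t)$ and $\hat b(t)=\hat b(T(t)/|T(t)|)$, and use a prime for the Levi-Civita derivative along $\gamma$. All implied constants below are independent of $x$ and $\epsilon$.

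The function $\hat b^3$ and its first derivatives are $O(\hat b^2)$, and its second derivatives are $O(\hat b)$. The normalization of $\gamma$ and the geodesic equation of $\norm{\cdot}_\epsilon$ therefore give
\begin{equation}\label{eq:almost_geodesic}
|T|=1+O(\epsilon \hat b^2), \qquad |T'|=O(\epsilon \hat b).
\end{equation}
Also $\hat b(t)=0$ for $t \leq \eta$. Let $w(t)=\sn(2t)/\sn(2\ell)$. Then $w''+4\kappa w=0$, and $|w'|\leq Cw$ for $\eta \leq t \leq \ell$. Define $\wt\rho(z)$ to be the $\norm{\cdot}_\epsilon$-length of the curve
\[
t \mapsto \exp_{\gamma(t)}\big(w(t)\,zT(t)\big),
\]
which joins $p$ to $\exp_x(zT(\ell))$. The vector in the statement is $T(\ell)$.

By the first variation formula, $d\wt\rho(0)$ is the differential of the norm $\norm{\cdot}_\epsilon$ at $T(\ell)$, restricted to the complex line through $T(\ell)$. Its value is $1$ on $T(\ell)$ and $O(\epsilon\beta^2)$ on $JT(\ell)$. This proves the estimate for $\nabla\wt\rho(0)$.

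The Laplacian $\Delta\wt\rho(0)$ is the sum of the second variations along $Y=wT$ and $Y=wJT$. The transversal curves of these variations are geodesics of $\omega$, so each second variation is the integral of
\[
\frac{|(Y')^\perp|^2-\ip{\Rm(Y,T)T,Y}}{|T|}+O(\epsilon\hat b)\left(|Y|^2+|Y'|^2\right),
\]
where $\perp$ denotes the component orthogonal to $T$. As $J$ is parallel, $(wJT)'=w'JT+wJT'$, while $((wT)')^\perp=w(T')^\perp$. Using \eqref{eq:almost_geodesic}, and the bound $|w'|\leq Cw$ where $\hat b \neq 0$, we find
\[
\Delta\wt\rho(0) \leq \int_0^\ell \left( w'^2-(4\kappa+b)w^2+C\epsilon\hat b\,w^2\right)dt \leq 2\ct(2\ell)-\frac12\int_0^\ell \hat b\,w^2\,dt
\]
for small $\epsilon$. In the last step we used $b \geq \hat b$ and $\int_0^\ell (w'^2-4\kappa w^2)\,dt=w'(\ell)$.

Finally, $\hat b(t)$ is uniformly bounded and uniformly Lipschitz. So $\hat b \geq \beta/2$ on an interval $[\ell-c'\beta,\ell]$, which lies in $[\eta,\ell]$ if $\beta>0$. On this interval $w$ is bounded below, because $w(\ell)=1$ and $|w'|\leq Cw$. Hence the last integral is at least $2c\beta^2$.
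\end{proof}

\subsection{A special supersolution}

For $0<R<D_\kappa$ define
\[
\chi_R(t)=-\int_t^R \frac{4\left(\sn(R)^2-\sn(s)^2\right)}{\sn(2s)}\,ds \quad \text{ for } 0\leq t\leq R,
\]
and $\chi_R(t)=0$ for $t \geq R$. On $(0,R)$ the function $\chi_R$ is negative and increasing. Since $\sn(2t)=2\sn(t)\cs(t)$, it satisfies
\begin{equation}\label{eq:ode}
\chi_R''+2\ct(2t)\chi_R'=-4.
\end{equation}
Moreover $\chi_R(t)=\sn(R)^2\log t^2+O(1)$ as $t \to 0$.

\begin{proposition}\label{prop:volume}
Keep the notation of Section~\ref{sec:perturbed}.
\begin{enumerate}
\item The function $\chi_R(d_p)$ is a supersolution on $B_R(p)\setminus\{p\}$, and $\Vol B_R(p) \leq V_\kappa(R)$.
\item Suppose $\zeta$ has compact support in $B_R(p)\setminus\{p\}$. Then there is $\epsilon>0$ such that $\Vol\{\rho<R'\} \leq V_\kappa(R')$ for all $R' \leq R$ sufficiently close to $R$.
\item Suppose $\kappa \leq 0$. Then there is $\epsilon>0$ such that $\Vol\{\rho<R\} \leq 2^nV_\kappa(R)$ for all $R>0$.
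\end{enumerate}
\end{proposition}

\begin{proof}
Let $A \geq 1$ and $\chi=\chi_R$. Suppose that $A\chi(\rho)$ is not a supersolution at a point $x$ with $0<\ell=\rho(x)<R$, and let $\psi$ be a function that witnesses this. With $T$ and $\wt\rho$ as in Lemma~\ref{lem:barrier}, we have $\psi(\exp_x(zT)) \leq A\chi(\wt\rho(z))$, with equality at $z=0$. We compare Laplacians at $z=0$, and use \eqref{eq:conventions} and $\omega_\psi(T,JT)>0$, to get
\begin{equation}\label{eq:contradiction}
0<4|T|^2+A\left(\chi''(\ell)\abs{\nabla\wt\rho(0)}^2+\chi'(\ell)\Delta\wt\rho(0)\right).
\end{equation}
We claim that the right hand side is non-positive in each of the three cases.

In (1), take $A=1$ and $\zeta=0$. Then $\beta=0$, and the claim follows from \eqref{eq:ode}.

In (2), take $A=1$ and $\chi=\chi_{R'}$. By \eqref{eq:ode}, the right hand side is at most
\[
\beta^2\left(C\epsilon\,(4+|\chi''(\ell)|)-c\,\chi'(\ell)\right).
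\]
If $\beta>0$ then $x \in \supp\zeta$, so $\ell$ lies in a fixed compact subinterval of $(0,R)$. On that interval $\chi''$ is bounded and $\chi'$ has a positive lower bound, uniformly for $R'$ near $R$. The claim follows for small $\epsilon$.

In (3), take $A=2$. Now $\chi''<0$ by \eqref{eq:ode}, so the right hand side is at most $8+2(\chi''+2\ct(2\ell)\chi')=0$.

Thus $A\chi(\rho)$ is a supersolution wherever it is negative, except at $p$. The volume bounds follow from Corollary~\ref{cor:pole}, with $a=A\sn(R)^2$ in (1) and (3), and $a=\sn(R')^2$ in (2).
\end{proof}

Part (1) is the inequality in Theorem~\ref{thm:absolute}.

\subsection{The relative inequality}

To prove Theorem~\ref{thm:relative} we replace the pole by a small ball. The mass carried by that ball is controlled by a form of the Chern--Levine--Nirenberg inequality~\cite{CLN1969} that uses only the gradient of the cutoff functions.

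\begin{lemma}\label{lem:cln}
Let $0<\sigma<r$ and $\Theta>0$. Suppose $\varphi$ is smooth near $\overline{B_r(p)}$, with $\omega_\varphi>0$ and with oscillation at most $\Theta$ on $B_r(p)$. Then
\[
\int_{B_{r-\sigma}(p)}\omega_\varphi^n \leq \left(2+\frac{n^2\Theta}{\sigma^2}\right)^n\int_{B_r(p)}\omega^n.
\]
\end{lemma}

\begin{proof}
After adding a constant, we can assume that $\Theta \leq \varphi \leq 2\Theta$. Let $S=\omega_\varphi^{j-1}\wedge\omega^{n-j}$, which is a closed positive form. Let $\xi \colon X \to [0,1]$ be a Lipschitz function that vanishes outside $B_r(p)$. Stokes' theorem and the Cauchy--Schwarz inequality give
\[
\int \xi^2\varphi\, dd^c\varphi\wedge S=-\int \xi^2 d\varphi\wedge d^c\varphi\wedge S-2\int \xi\varphi\, d\xi\wedge d^c\varphi\wedge S \leq \int\varphi^2\, d\xi\wedge d^c\xi\wedge S.
\]
Add $\int\xi^2\varphi\,\omega\wedge S$ to both sides, use \eqref{eq:conventions}, and divide by $\Theta$. The result is
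\[
\int\xi^2\,\omega_\varphi\wedge S \leq \left(2+\Theta\norm{\nabla\xi}_\infty^2\right)\int_{\{\xi>0\}}\omega\wedge S.
\]
Now apply this for $j=n,\dots,1$, with functions of $d_p$ that pass from $1$ to $0$ across consecutive shells of width $\sigma/n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relative}]
By scaling, we can assume that $\kappa \in \{0,-1\}$. Let $\sigma=r/3$ if $\kappa=0$, and $\sigma=\min\{r,1\}/3$ if $\kappa=-1$. Put $r_0=r-2\sigma$, $\chi=\chi_R$ and $W=B_{r-\sigma}(p)$.

Choose $q \in C^\infty(W)$ such that $q \geq \chi(r_0)$ everywhere, $q=\chi(r_0)$ on $\overline{B_{r_0}(p)}$, and $q>0$ outside a compact set $K \subset W$. Define
\[
u=\min\big\{q,\ \chi(\max\{d_p,r_0\})\big\} \ \text{ on } W, \qquad u=\chi(d_p) \ \text{ elsewhere}.
\]
Then $\{u<0\}=B_R(p)$ and $\min u=\chi(r_0)$. Hypothesis (1) of Proposition~\ref{prop:mass} holds by Proposition~\ref{prop:volume}(1) and Observation~\ref{obs:min}, and hypothesis (2) holds for any sufficiently large $F$.

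Take $L=\overline{B_r(p)}$. The function $\varphi$ given by Proposition~\ref{prop:mass} satisfies $\chi(r_0)-\tau \leq \varphi \leq \chi(r)$ on $L$. We bound $\int_W\omega_\varphi^n$ by Lemma~\ref{lem:cln} and let $\tau \to 0$. This yields
\[
\Vol B_R(p) \leq \left(2+n^2\,\frac{\chi(r)-\chi(r_0)}{\sigma^2}\right)^n\Vol B_r(p).
\]
To conclude, notice that
\[
\frac{\chi(r)-\chi(r_0)}{\sigma^2} \leq \frac{8\sn(R)^2}{\sigma\sn(2r_0)} \leq C\,\frac{\sn(R)^2}{\sn(r)^2}
\]
for an absolute constant $C$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:compactness}]
We can assume that $\kappa \leq 0$. By Theorem~\ref{thm:relative}, the number of disjoint balls of radius $r$ in a ball of radius $R$ is bounded in terms of $n$, $\kappa$, $r$ and $R$. So (1) follows from Gromov's precompactness criterion. Part (2) follows from the Margulis lemma of Breuillard, Green and Tao~\cite[Corollary 1.15]{BGT2012}, which holds in any metric space whose balls of radius $4$ are covered by a bounded number of balls of radius $1$. For (3), apply Theorem~\ref{thm:absolute} to the universal cover, and use Milnor's counting argument~\cite{Mil1968} and Gromov's theorem on groups of polynomial growth~\cite{Gro1981}.
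\end{proof}

\subsection{The case of equality}

For a unit vector $v$, let $\Rc_v=\Rm(\cdot,v)v$ be the Jacobi operator, and let $E_v$ be the orthogonal complement of $\{v,Jv\}$. The next observation goes back to Berger~\cite{Ber1966}.

\begin{lemma}\label{lem:berger}
If $b(v)=0$, then $\Rc_vJv=4\kappa Jv$ and $\tr(\Rc_v|_{E_v}) \geq (2n-2)\kappa$.
\end{lemma}

\begin{proof}
The vector $v$ minimizes $H$ on its unit sphere. Let $e \in E_v$ be a unit vector. The derivative of $H$ at $v$ in the direction $e$ is $4\ip{\Rc_vJv,Je}$, and it vanishes. This gives the first assertion. Next, let $B=\ip{\Rc_ve,e}+\ip{\Rc_vJe,Je}$. The average of $H(v\cos t+e'\sin t)$, as $e'$ runs over the unit circle of the complex line through $e$, is
\[
H(v)\cos^4t+4B\cos^2t\sin^2t+H(e)\sin^4t.
\]
This function has a minimum at $t=0$, so $B \geq H(v)/2=2\kappa$. Now sum over a unitary basis of $E_v$.
\end{proof}

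\begin{proof}[End of the proof of Theorem~\ref{thm:absolute}]
Suppose that $\Vol B_R(p)=V_\kappa(R)$. For a unit vector $v \in T_pX$, let $\gamma_v(t)=\exp_p(tv)$, and let $j(v,t)$ be the Jacobian of $\exp_p$ in polar coordinates. Let $S_t$ be the closed set of those $v$ for which $\gamma_v$ is minimizing on $[0,t]$.

Fix $\zeta$ and $\epsilon$ as in Proposition~\ref{prop:volume}(2), and put $I(v)=\int_0^R\hat b(\dot\gamma_v)^3dt$. For $R'<R$ close to $R$,
\[
\Vol\big(B_R(p)\setminus\{\rho<R'\}\big) \geq V_\kappa(R)-V_\kappa(R').
\]
Each point of the set on the left has the form $\gamma_v(t)$ with $R' \leq t<R$ and $v \in S_t$. Since $R' \leq \rho(\gamma_v(t)) \leq t-\epsilon I(v)$, we have $I(v) \leq (R-R')/\epsilon$. Therefore
\[
V_\kappa(R)-V_\kappa(R') \leq \int_{R'}^R\int_{S_{R'}\cap\{I\leq (R-R')/\epsilon\}}j(v,t)\,dv\,dt.
\]
Divide by $R-R'$ and let $R' \to R$. The inner domains decrease to $S_R\cap\{I=0\}$. Then let the sets $\{\zeta>0\}$ increase to $B_R(p)\setminus\{p\}$. We obtain
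\begin{equation}\label{eq:sphere}
V_\kappa'(R) \leq \int_Z j(v,R)\,dv, \qquad Z:=\{v \in S_R : b(\dot\gamma_v)=0 \text{ on } [0,R]\}.
\end{equation}

Let $v \in Z$. By Lemma~\ref{lem:berger}, the Jacobi equation along $\gamma_v$ splits into an equation on $\Rb J\dot\gamma_v$, with curvature $4\kappa$, and an equation on $E_{\dot\gamma_v}$, whose curvature has trace at least $(2n-2)\kappa$. Bishop's comparison argument, applied to the second equation, gives
\[
j(v,R) \leq \tfrac12\sn(2R)\sn(R)^{2n-2},
\]
with equality only if $\Rc=\kappa\,\mathrm{Id}$ on $E_{\dot\gamma_v(t)}$ for all $t \in [0,R]$. The right hand side is the Jacobian in $X_\kappa$, and its integral over the unit sphere is $V_\kappa'(R)$.

So \eqref{eq:sphere} forces $Z$ to have full measure, with equality for almost every $v$. By continuity, every $\gamma_v$ is minimizing on $[0,R]$ and has the same Jacobi operator as a geodesic of $X_\kappa$. Hence the exponential maps, together with a unitary identification of the tangent spaces, define an isometry from a ball in $X_\kappa$ onto $B_R(p)$. It is holomorphic because both complex structures are parallel and they agree at the center. The converse is clear.
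\end{proof}

\section{Entropy rigidity for K\"ahler metrics}

This section contains the proof of Theorem~\ref{thm:entropy}, whose hypotheses are now in force. Let $M=\Gamma\backslash X$, and let $\phi_t$ be the geodesic flow on the unit tangent bundle $SM$. The function $b=H+4$ descends to $SM$, and our goal is to show that it vanishes identically.

\subsection{A special invariant measure}

\begin{proposition}\label{prop:measure}
There is a $\phi_t$-invariant probability measure $\mu$ on $SM$ such that
\begin{enumerate}
\item its entropy satisfies $h_\mu \geq 2n$,
\item $b=0$ on $\supp\mu$,
\item the geodesics tangent to $\supp\mu$ have no conjugate points.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\zeta$ equal to $0$ on $B_1(p)$ and to $1$ outside a compact set. Since $M$ is compact, the assumptions of Section~\ref{sec:perturbed} hold. By Proposition~\ref{prop:volume}(3), there are $\epsilon,C>0$ such that $\Vol\{\rho<R\} \leq Ce^{2nR}$ for all $R$.

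For each $x \in X$ choose, in a measurable way, a minimizing unit speed geodesic $\gamma_x$ of $\omega$ from $p$ to $x$. Put $I(x)=\int b(\dot\gamma_x)^3dt$. Computing the perturbed length of $\gamma_x$ gives
\begin{equation}\label{eq:shortcut}
\rho(x) \leq d_p(x)-\epsilon I(x)+C.
\end{equation}
As $h_{vol}(X)=2n$, there are $R_k \to \infty$ and $\eta_k \to 0$ with $\eta_kR_k \to \infty$ and $\Vol B_{R_k}(p) \geq e^{(2n-\eta_k)R_k}$. By \eqref{eq:shortcut}, the points of $B_{R_k}(p)$ with $\epsilon I \geq \eta_kR_k$ have total volume $O(e^{2n(1-\eta_k)R_k})$. Hence the remaining points have volume at least $e^{(2n-o(1))R_k}$.

Let $\sigma$ be one tenth of the injectivity radius of $M$. Some shell $\{t_k \leq d_p<t_k+\sigma\}$ with $t_k \leq R_k$ meets the set of remaining points in volume at least $e^{(2n-o(1))R_k}$. Theorem~\ref{thm:absolute} shows that $t_k/R_k \to 1$. Choose a maximal $10\sigma$-separated subset of this intersection, and let $\mathcal{E}_k \subset SM$ be the projection of the set of initial vectors of the corresponding geodesics $\gamma_x$. Then
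\[
\#\mathcal{E}_k \geq e^{(2n-o(1))t_k}.
\]
Two of these geodesics start at the same point of $X$ and are at least $8\sigma$ apart at time $t_k$. At some time in $[0,t_k]$ they are exactly $8\sigma$ apart in $X$, and hence also in $M$. So $\mathcal{E}_k$ is $(t_k,8\sigma)$-separated for the geodesic flow.

Let $\mu$ be a weak limit point of the measures
\[
\frac{1}{t_k\,\#\mathcal{E}_k}\sum_{v\in\mathcal{E}_k}\int_0^{t_k}\delta_{\phi_tv}\,dt.
\]
By Misiurewicz's proof of the variational principle (see the proof of~\cite[Theorem 8.6]{Wal1982}), $\mu$ is invariant and $h_\mu \geq \liminf t_k^{-1}\log\#\mathcal{E}_k \geq 2n$. The bound on $I$ gives $\int b^3d\mu=0$, which proves (2). Finally, for each $t>0$, the vectors whose lifted geodesic is minimizing on $[-t,t]$ form a closed set, and its mass under the measures above tends to $1$. This proves (3).
\end{proof}

\subsection{Lyapunov exponents}

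Let $\Lambda=\supp\mu$. Write $\Sigma(v)$ for the sum of the positive Lyapunov exponents at $v$, counted with multiplicity. We will use the following two facts about $C^2$ diffeomorphisms of closed manifolds, applied to $\phi_1$.

\begin{theorem}\cite{Rue1978,LY1985}\label{thm:LY}
Every invariant probability measure $\mu$ satisfies $h_\mu \leq \int\Sigma\,d\mu$. If equality holds, then the conditional measures of $\mu$ on unstable manifolds are equivalent to the Riemannian measures of those manifolds.
\end{theorem}

The second assertion combines Theorem A and Corollary 6.1.4 of~\cite{LY1985}. The next proof adapts the computation of Freire and Ma\~n\'e~\cite{FM1982}.

\begin{proposition}\label{prop:lyapunov}
We have $h_\mu=\int\Sigma\,d\mu=2n$. Moreover, for every $v \in \Lambda$, the operator $\Rc_v$ equals $-4$ on $\Rb Jv$ and $-\mathrm{Id}$ on $E_v$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:berger}, the Jacobi equation splits along every geodesic in $\Lambda$. The factor $\Rb Jv$ has curvature $-4$ and contributes the exponents $\pm2$.

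Since there are no conjugate points, Green's construction (see~\cite{Ebe1973,FM1982}) provides a bounded measurable field of symmetric operators $U_v$ on $E_v$, for $v \in \Lambda$, which solves
\[
U'+U^2+\Rc|_E=0
\]
along orbits. We take the trace, integrate, and use the invariance of $\mu$ together with Lemma~\ref{lem:berger}:
\[
\int\tr U^2\,d\mu=-\int\tr(\Rc|_E)\,d\mu \leq 2n-2.
\]

Let $\lambda_1,\dots,\lambda_{2n-2}$ be the Lyapunov exponents of the equation $Y'=UY$. The graph of $U$ is an invariant Lagrangian subbundle for the Jacobi equation on $E$, so the exponents of that equation are the numbers $\pm\lambda_i$. Thus $\Sigma=2+\sum|\lambda_i|$.

Let $P^+$ and $P^-$ be the orthogonal projections onto the sums of the Oseledets spaces of $Y'=UY$ with non-negative and with negative exponents, respectively. Along an invariant subbundle with orthogonal projection $P$, volume grows at the infinitesimal rate $\tr(PU)$. Therefore
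\[
\int\sum|\lambda_i|\,d\mu=\int\left(\tr(P^+U)-\tr(P^-U)\right)d\mu \leq \int\tr|U|\,d\mu \leq \int\frac{\tr U^2+2n-2}{2}\,d\mu \leq 2n-2.
\]
So $2n \leq h_\mu \leq \int\Sigma\,d\mu \leq 2n$, and all of these inequalities are equalities.

Equality in the middle inequality of the last display gives $U^2=\mathrm{Id}$ almost everywhere. Equality in the first one then shows that the image of $P^\pm$ is the $(\pm1)$-eigenspace of $U$. These images are invariant under the equation $Y'=UY$. Hence, along almost every orbit, $E$ is spanned by Jacobi fields with $Y'=Y$ or $Y'=-Y$. Such fields satisfy $Y''=Y$, so $\Rc|_E=-\mathrm{Id}$ almost everywhere. By continuity this holds on all of $\Lambda$.
\end{proof}

\subsection{Final steps}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
By Proposition~\ref{prop:lyapunov}, the Jacobi equation along $\Lambda$ is that of $\CH^n$. So $\Lambda$ is a compact hyperbolic set for the geodesic flow. Its points have local strong stable and unstable manifolds of uniform size, which have dimension $2n-1$ and vary continuously.

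Proposition~\ref{prop:lyapunov} also gives equality in Theorem~\ref{thm:LY}. Since $\Lambda$ is closed and has full measure, it contains a neighborhood of $v$ in $W^u(v)$ for almost every $v$. By Poincar\'e recurrence and the expansion along unstable manifolds, it contains all of $W^u(v)$ for almost every $v$. Such vectors are dense in $\Lambda$, so $\Lambda$ contains the local unstable manifold of each of its points. The inverse flow has the same entropy and the same sum of positive exponents. Hence $\Lambda$ also contains the local stable manifold of each of its points.

Now fix $v \in \Lambda$. The points $\phi_tv'$, with $t$ small and $v' \in W^u(v)$ near $v$, form a disc of dimension $2n$ in $\Lambda$. The local stable manifolds through this disc are transverse to it and lie in $\Lambda$. As $\dim SM=4n-1$, invariance of domain shows that they cover a neighborhood of $v$. Thus $\Lambda$ is open as well as closed, and $\Lambda=SM$.

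By Proposition~\ref{prop:measure}(2), we conclude that $H \equiv -4$. Since $X$ is complete and simply connected, it is holomorphically isometric to $\CH^n$.
\end{proof}

\appendix

\section{Proof of Proposition~\ref{prop:mass}}\label{sec:mass}

Because $X$ may be non-compact with unbounded geometry, we solve a Dirichlet problem on a large domain. That domain need not be pseudoconvex. To produce a subsolution we enlarge the metric conformally near the boundary, a device also used in~\cite{LT2020}. The new metric is only Hermitian, but its torsion is small. The existence theorem we need is the following.

\begin{theorem}\cite[Theorem 1.1]{GL2010}\label{thm:GL}
Let $(\overline{\Omega},\theta)$ be a compact Hermitian manifold with smooth non-empty boundary, let $f \in C^\infty(\overline{\Omega})$ be positive, and let $m>0$. Suppose that $\psi \in C^\infty(\overline{\Omega})$ satisfies $\theta+dd^c\psi>0$ and $(\theta+dd^c\psi)^n \geq e^{m\psi}f\theta^n$. Then there is $\varphi \in C^\infty(\overline{\Omega})$ with
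\[
\theta+dd^c\varphi>0, \qquad (\theta+dd^c\varphi)^n=e^{m\varphi}f\theta^n, \qquad \varphi \geq \psi, \qquad \varphi=\psi \ \text{ on } \partial\Omega.
\]
\end{theorem}

On a closed K\"ahler manifold the same statement holds, without the boundary condition, by the Aubin--Yau theorem~\cite{Yau1978} and the maximum principle.

\begin{proof}[Proof of Proposition~\ref{prop:mass}]
Put $N=\tau-\min u$. Fix a $C^1$ function $G \colon \Rb \to [0,1+\tau]$ with the following properties: $G=0$ on $[-\tau,\infty)$; $G'<0$ on $(-\infty,-\tau)$; $G(t)=(t+\tau)^2$ for $t$ slightly smaller than $-\tau$; and $G \geq 1$ on $(-\infty,-2\tau]$. There is a constant $C_G$ such that
\begin{equation}\label{eq:weight}
G \leq C_G|G'| \quad \text{ on } [-N,\infty).
\end{equation}
We will choose, in this order, a small $\delta>0$, a small $s>0$, and a large $m$.

\medskip
\noindent\emph{Step 1: the equation.}
Suppose first that $X$ is not compact. By completeness, there is a smooth compactly supported function $\lambda \colon X \to [0,1]$ with $|\nabla\lambda| \leq \delta$ and $\lambda=1$ near $L\cup\supp u$. Let $s<1/2$ be a regular value of $\lambda$, and set
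\[
\Omega=\{\lambda>s\}, \qquad \theta=\lambda^{-2}\omega.
\]
Then $d\theta=\alpha\wedge\theta$, where $\alpha=-2\,d\lambda/\lambda$ satisfies $|\alpha|_\theta \leq 2\delta$.

Fix a smooth function $y \colon [1,\infty) \to [-N,-\tau]$ with $y(1)=-\tau$ and $y=-N$ on $[2,\infty)$. Put $\psi=y(\lambda/s)$. On the set $\{s \leq \lambda \leq 2s\}$ we have $\omega \leq 4s^2\theta$, so
\[
dd^c\psi=\frac{y''}{s^2}\,d\lambda\wedge d^c\lambda+\frac{y'}{s}\,dd^c\lambda \geq -C_y\left(\delta^2+s\norm{\nabla^2\lambda}_\infty\right)\theta,
\]
where $C_y$ depends only on $y$. Choosing $\delta$ and then $s$ small, we get $\theta+dd^c\psi \geq \theta/2$ on this set. Elsewhere $\psi=-N$. If $X$ is compact, simply take $\Omega=X$, $\theta=\omega$, $\alpha=0$ and $\psi=-N$.

Write $\theta_\varphi=\theta+dd^c\varphi$, and consider the equation
\begin{equation}\label{eq:MA}
\theta_\varphi^n=\left(e^{m\varphi}+e^{m(\varphi-q)}F\right)\theta^n.
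\end{equation}
For large $m$, the function $\psi$ is a subsolution. Indeed, on $\{s \leq \lambda \leq 2s\}$ we have $F=0$, and it suffices that $e^{-m\tau} \leq 2^{-n}$. Elsewhere, since $q \geq u \geq \tau-N$, it suffices that $e^{-mN}+e^{-m\tau}\max F \leq 1$. Theorem~\ref{thm:GL}, applied to each component of $\Omega$, gives a solution $\varphi$ with $\theta_\varphi>0$, $\varphi \geq -N$, and $\varphi=-\tau$ on $\partial\Omega$.

\medskip
\noindent\emph{Step 2: the bound $\varphi \leq u$.}
Suppose that $\varphi-u$ has a positive maximum. It is attained at an interior point $x$.

If $u(x)=0$, then $\varphi$ has a positive maximum at $x$, because $u \leq 0$. So $\theta_\varphi \leq \theta$ at $x$, which contradicts \eqref{eq:MA}.

If $u(x)<0$, then $\theta=\omega$ near $x$, and a translate of $\varphi$ touches $u$ from below at $x$. So $u$ is not a supersolution at $x$. By hypothesis (1), $x \in K$ and $u(x)=q(x)$. Since $u \leq q$, the function $\varphi-q$ has a positive local maximum at $x$. Hence $0<\omega_\varphi \leq \omega_q$ at $x$, and hypothesis (2) gives $\omega_\varphi^n \leq F\omega^n$ there. This contradicts \eqref{eq:MA} again.

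Thus $\varphi \leq u$. In particular $\varphi \leq q$ on $W$, and so
\begin{equation}\label{eq:core}
e^{m(\varphi-q)}F\omega^n \leq \min\{F\omega^n,\omega_\varphi^n\} \quad \text{ on } W.
\end{equation}

\medskip
\noindent\emph{Step 3: approximate conservation of mass.}
For $1 \leq j \leq n$ let $S_j=\theta^{n-j}\wedge\theta_\varphi^{j-1}$, and put $S_0=0$. Define
\[
M_j=\int_\Omega G(\varphi)\,\theta^{n-j}\wedge\theta_\varphi^j \quad (0\leq j\leq n), \qquad
Q_j=\int_\Omega |G'(\varphi)|\,d\varphi\wedge d^c\varphi\wedge S_j \quad (1\leq j\leq n).
\]
These numbers are non-negative. Let $M^*=\max_jM_j$ and $Q=\sum_jQ_j$. Since $G(\varphi)=0$ on $\partial\Omega$, Stokes' theorem gives
\[
M_j-M_{j-1}=\int_\Omega G(\varphi)\,dd^c\varphi\wedge S_j=Q_j+\int_\Omega G(\varphi)\,d^c\varphi\wedge dS_j.
\]
As $d\theta_\varphi=d\theta=\alpha\wedge\theta$, we have
\[
dS_j=\alpha\wedge\big((n-j)S_j+(j-1)S_{j-1}\big).
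\]
The forms $S_i$ are positive. So the Cauchy--Schwarz inequality, \eqref{eq:weight}, and the bound $|\alpha|_\theta \leq 2\delta$ yield
\[
\abs{\int_\Omega G(\varphi)\,d^c\varphi\wedge\alpha\wedge S_i} \leq Q_i^{1/2}\left(C_G\,\delta^2M_{i-1}\right)^{1/2}.
\]
It follows that
\begin{equation}\label{eq:step}
M_j-M_{j-1} \geq Q_j-C\delta\,(Q+M^*),
\end{equation}
where $C$ depends only on $n$ and $C_G$. In particular $C$ is independent of $\delta$, $s$ and $m$, so we can require that $4nC\delta \leq \tau$.

Summing \eqref{eq:step} over all $j$ gives $M^* \geq Q-nC\delta(Q+M^*)$, and hence $Q \leq 3M^*$. Now choose $k$ with $M_k=M^*$, and sum \eqref{eq:step} over $j>k$. We obtain
\begin{equation}\label{eq:conservation}
M_n \geq (1-4nC\delta)M^* \geq (1-\tau)M_0.
\end{equation}

\medskip
\noindent\emph{Step 4: conclusion.}
On $\{u<-2\tau\}$ we have $\theta=\omega$ and $G(\varphi) \geq 1$, so $M_0 \geq \int_{\{u<-2\tau\}}\omega^n$. On the other hand, $\varphi<-\tau$ wherever $G(\varphi) \neq 0$. So \eqref{eq:MA} and \eqref{eq:core} give
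\[
M_n \leq (1+\tau)\,e^{-m\tau}\int_\Omega\theta^n+(1+\tau)\int_W\min\{F\omega^n,\omega_\varphi^n\}.
\]
The pair $(\Omega,\theta)$ does not depend on $m$, so the first term is at most $\tau$ when $m$ is large. The proposition now follows from \eqref{eq:conservation}.
\end{proof}

\end{document}
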